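\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\tpoint}[1]{\par\medskip\noindent\refstepcounter{subsection}{\bf\thesubsection.} {\em #1. ---} }
\newcommand{\epoint}[1]{\par\medskip\noindent\refstepcounter{subsection}\thesubsection. {\em #1.} }
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbf H}
\newcommand{\tripod}{\mathbb P^1-\{0,1,\infty\}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fr}{Fr}

\title[Non-geometric pro-$p$ sections]{Non-geometric pro-$p$ sections on every hyperbolic curve via cup products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H30, Secondary 11R34, 11G30, 55S30}
\keywords{Section conjecture, Galois cohomology, Lower central series, Cup products, Massey products}

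\begin{document}

\begin{abstract}
For any prime $p$ and any hyperbolic curve over a number field or a finite extension of $\Q_p$, we show that the pro-$p$ version of Grothendieck's section conjecture fails over all sufficiently large finite extensions of the ground field. When cup products in Galois cohomology have large rank, a generic section of the Jacobian which survives the first of Ellenberg's nilpotent obstructions lifts through all of them, and we construct number fields with such cup products. For $\tripod$, this gives a positive proportion of pairs of $p$-units which no pro-$p$ obstruction can tell from points of the curve.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a hyperbolic curve over a field $k$ of characteristic $0$, let $p$ be a prime, and let $\pi$ be the maximal pro-$p$ quotient of $\pi_1^{\rm et}(X_{\bar k})$. Pushing out the homotopy exact sequence gives
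\begin{equation}\label{hes}
1\to\pi\to\pi_1^{(p)}(X)\to G_k\to 1,\qquad G_k=\Gal(\bar k/k).
\end{equation}
A {\em pro-$p$ section} is a $\pi$-conjugacy class of splittings of \eqref{hes}. Call it {\em geometric} if its image lies in a decomposition group of a $k$-point of the smooth compactification of $X$, so that it comes from a rational point or from a cusp. The {\em pro-$p$ section conjecture} for $X$ asserts that all pro-$p$ sections are geometric. Grothendieck's conjecture is the same assertion for the full fundamental group.

The pro-$p$ version is the one that nilpotent obstructions can reach. A base point identifies pro-$p$ sections with $H^1(G_k,\pi)$, and those of the generalized Jacobian $\Jac X$ with $H^1(G_k,\pi/[\pi]_2)$, where $[\pi]_n$ is the lower central series. Ellenberg \cite{E} proposed to decide which sections of $\Jac X$ lift to $X$ by means of the successive obstructions
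$$\delta_n:H^1(G_k,\pi/[\pi]_n)\to H^2(G_k,[\pi]_n/[\pi]_{n+1}).$$
For $X=\tripod$, Wickelgren \cite{W1,W2,W3} expressed parts of them as Massey products, with the aim of describing all the sections. We study how much the whole tower obstructs, and find that for every curve and every prime it eventually obstructs too little.

\tpoint{Theorem}\label{introA}{\em Let $p$ be a prime, and let $X$ be a hyperbolic curve over a number field or a finite extension of $\Q_p$. There is a finite extension $K$ of the ground field such that, over every finite extension of $K$, the curve $X$ has continuum many non-geometric pro-$p$ sections.}

\medskip
Nothing is assumed about the reduction of $X$, the regularity of $p$, or class groups. The two cases are Corollaries \ref{global} and \ref{local}.

For $\tripod$, whose Jacobian is $\mathbb G_m\times\mathbb G_m$, the non-geometric sections can be placed over rational points of the Jacobian.

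\tpoint{Theorem}\label{introB}{\em Let $p$ be a prime and $\epsilon>0$. Every number field has a finite extension $K$ with the following property, where $U=\mathcal O_K[1/p]^*$. For all $(a,b)\in U\times U$ outside a proportion at most $\epsilon$ of the classes modulo $p$th powers, the vanishing of
$$a\cup b\in H^2(\mathcal O_K[1/p],\Z_p(2))$$
implies that $(a,b)$ lifts to a pro-$p$ section of $\mathbb P^1_K-\{0,1,\infty\}$. The pairs which lift contain a coset of a subgroup of finite index in $U\times U$.}

\medskip
This is Corollary \ref{tripod}. By Siegel's theorem only finitely many of these pairs satisfy $a+b=1$.

The method is as follows. The groups in which the $\delta_n$ take values are in general non-zero for all $n$, and we do not try to make them vanish. Instead, we cancel each obstruction by changing an earlier stage of the lift. To first order, the effect of such a change is its cup product with the abelianized section. Suppose that $H^2(G,\F_p)$ has dimension $m$, and that every non-zero linear form on it gives a pairing on $H^1(G,\F_p)$ whose rank is large compared with $m$. Then, for a generic abelianized section, all the obstructions after $\delta_2$ can be cancelled. This is Theorem \ref{main}.

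Over a large $p$-adic field the hypothesis follows from Tate duality. Over a number field it must also hold for linear forms coming from the class group. In Theorem \ref{fields} we construct extensions in which $m$ stays bounded while all these ranks become arbitrarily large.

\epoint{Remark} The extension $K$ is essential to the proof, and we make no claim about a given curve over its original ground field. Our results also do not contradict Grothendieck's conjecture for the full fundamental group. They show that the pro-$p$ quotient cannot replace that group for any curve, and the same holds after passing to a finite \'etale cover (Remark \ref{covers}).

\subsection{Relation with other work}
The first non-geometric pro-$p$ sections over number fields and $p$-adic fields are due to Hoshi \cite{H}; see also \cite[Ch.~14]{St}. Those examples use regular primes and special curves, such as Fermat curves, for which the Galois action factors through a free pro-$p$ group and the obstruction groups vanish. To our knowledge, they are the only kind known before. In the positive direction, Mochizuki \cite{M} proved that distinct rational points give distinct pro-$p$ sections. Pop \cite{P} proved a birational pro-$p$ section conjecture over $p$-adic fields, and Luo and Watanabe \cite{LW} recently proved the pro-$p$ conjecture for generic pointed curves of genus at least $3$.

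Several ideas below have precedents. That $\delta_2$ is quadratic goes back to Zarhin \cite{Z}. Correcting an error by commutators of lower weight is the device used in the classification of Demushkin groups \cite{L}. Counting zeros of forms of large rank follows Birch \cite{B}. Keeping a class group fixed in a ramified tower, using governing fields and free modules of units, is a technique of Ozaki \cite{O}; see also \cite{HMR}.

\section{Vanishing of the $n$-nilpotent obstructions}

This section proves Theorem \ref{main}, which is a statement in group cohomology. Points \ref{not2} to \ref{obs} fix notation and recall standard material.

\subsection{Notation}\label{not2}
Let $\pi$ be a finitely generated pro-$p$ group. All subgroups are closed, and $[x,y]=xyx^{-1}y^{-1}$. For a normal subgroup $Y$, put $Y^+=Y^p[Y,\pi]$. Set
$$A=\pi/[\pi]_2,\qquad B=[\pi]_2/[\pi]_3,\qquad V=A/pA,\qquad M_3=[\pi]_3/[\pi]_3^+ .$$
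We assume that $A$ and $B$ are torsion-free, and that $A$ has rank $r\geq2$.

Let $G$ be a profinite group acting continuously on $\pi$, and {\em trivially on the finite group $\pi/\pi^{++}$}. We are also given a finite, possibly empty, family of continuous homomorphisms $G_v\to G$, indexed by $v\in S_0$. In the applications these are the Galois groups at the bad primes away from $p$.

\subsection{Relative cohomology}\label{rel}
For a profinite $G$-module $M$, let $\HH^n(M)$ be the cohomology of the complex of continuous cochains
$$C^n(G,M)\oplus\bigoplus_vC^{n-1}(G_v,M),\qquad \partial(z,(\zeta_v))=(\partial z,(z|_{G_v}-\partial\zeta_v)).$$
There are the usual long exact sequences in $M$, and an exact sequence
\begin{equation}\label{cone}
\cdots\to\bigoplus_vH^{n-1}(G_v,M)\to\HH^n(M)\to H^n(G,M)\to\bigoplus_vH^n(G_v,M)\to\cdots.
\end{equation}
Write $\HH^n=\HH^n(\F_p)$. We assume that $d=\dim\HH^1$ and $m=\dim\HH^2$ are finite.

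Cup products are given by $(z,(\zeta_v))\cup(c,(\gamma_v))=(z\cup c,(\zeta_v\cup c))$. A class in $\HH^1$ has an underlying homomorphism $G\to\F_p$ which vanishes on every $G_v$, and the product of two such classes is $(b\cup a,0)$. This product is anticommutative, since $a\cup b+b\cup a=-\partial(ab)$. We say that the {\em cup rank is at least $R$} if, for every non-zero linear form $\lambda$ on $\HH^2$, the pairing $\lambda(b\cup a)$ on $\HH^1$ has rank at least $R$.

Let $M$ be a free $\Z_p$-module of rank $t$ with trivial action on $M/pM$. For $i\leq2$, the module $\HH^i(M)=\varprojlim\HH^i(M/p^j)$ is finitely generated, and $\HH^i(M)/p$ embeds in $\HH^i\otimes M/pM$. The sequence $0\to M\to M\to M/pM\to0$ also shows that
\begin{equation}\label{codim}
\dim\operatorname{coker}\big(\HH^1(M)\to\HH^1\otimes M/pM\big)\leq mt,\qquad \dim\HH^1(M)[p]\leq t.
\end{equation}
Similarly, the image of $\HH^1(\Z/p^2)$ in $\HH^1$ has codimension at most $m$.

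\subsection{Ellenberg's obstructions}\label{obs}
Let $Q$ be a profinite group with $G$-action. A {\em framed cocycle} in $Q$ is a continuous cocycle $s:G\to Q$ together with elements $\gamma_v\in Q$ such that $s(g)=\gamma_v^{-1}\,g\gamma_v$ for $g\in G_v$. For abelian $Q$ these are the $1$-cocycles of \ref{rel}.

Let $\tilde Q\to Q$ be an equivariant surjection with abelian kernel $Z$, and choose continuous lifts $\tilde s$ and $\tilde\gamma_v$. Give $Z$ the twisted action $g*z=\tilde s(g)\,gz\,\tilde s(g)^{-1}$. Then
$$o(g,h)=\tilde s(g)\,g\tilde s(h)\,\tilde s(gh)^{-1},\qquad o_v(g)=\tilde s(g)\,(g\tilde\gamma_v)^{-1}\,\tilde\gamma_v$$
form a $2$-cocycle. Replacing $(\tilde s,\tilde\gamma_v)$ by $(z\tilde s,\tilde\gamma_v\zeta_v)$ changes it by $\partial(z,(\zeta_v))$. So its class in $\HH^2(Z)$ vanishes if and only if the framed cocycle lifts to $\tilde Q$. For $\pi/[\pi]_3\to A$, we obtain the map
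$$\delta_2:\HH^1(A)\to\HH^2(B).$$
We write $[z\cup c]$ for a cup product followed by the commutator pairing.

\tpoint{Lemma}\label{quad}{\em For $c,z\in\HH^1(A)$ we have $\delta_2(c+z)=\delta_2c+\delta_2z+[z\cup c]$. Moreover, $[z\cup z]\in2\HH^2(B)$.}

\begin{proof}
Lift $(c,\gamma_v)$ and $(z,\zeta_v)$ to $\pi/[\pi]_3$, and use $(\tilde c\tilde z,\tilde\gamma_v\tilde\zeta_v)$ as a lift of the sum. Commutators are central, so $o$ acquires the extra term $[z(g),gc(h)]$ and $o_v$ acquires $[\zeta_v,c(g)]$. This gives the formula.

The last assertion matters only for $p=2$. Write the reduction of $z$ as $\sum z_i\otimes x_i$, with $(x_i)$ a basis of $V$. The image of $[z\cup z]$ in $\HH^2\otimes B/2B$ is $\sum_{i<j}(z_i\cup z_j-z_j\cup z_i)\otimes[x_i,x_j]=0$.
\end{proof}

\tpoint{Lemma}\label{group}{\em Let $Y$ be a normal subgroup of $\pi$, and put $Y_1=[Y,\pi]$.
\begin{enumerate}
\item $[Y,[\pi]_2]\subseteq[Y_1,\pi]$ and $[Y^+,\pi]=Y_1^+$.
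\item If $Y$ is $G$-stable and $G$ acts trivially on $Y/Y^{++}$, then $G$ acts trivially on $Y_1/Y_1^{++}$ and on $Y^+/Y^{+++}$.
\end{enumerate}}

\begin{proof}
The inclusion in (1) is the three subgroups lemma. The equality holds because, modulo $[Y_1,\pi]$, the commutator is bimultiplicative on $Y\times\pi$.

The same two arguments give $[Y,Y'^+]\subseteq[Y,Y']^+[Y_1,Y']$ for any normal subgroup $Y'$. Taking $Y'=\pi$ gives $[Y,\pi^+]\subseteq Y_1^+$. Taking $Y'=\pi^+$ then gives
$$[Y,\pi^{++}]\subseteq Y_1^{++}[Y_1,\pi]^+=Y_1^{++}.$$
For $g\in G$, $y\in Y$ and $x\in\pi$, write $gy=yw$ and $gx=xu$, with $w\in Y^{++}$ and $u\in\pi^{++}$. Modulo $Y_1^{++}=[Y^{++},\pi]$, the element $w$ is central and $u$ commutes with $Y$. Hence $g[y,x]\equiv[y,x]$. Modulo the larger group $Y^{+++}$ we also have $w^p\equiv1$, so $g(y^p)\equiv y^p$. This proves (2).
\end{proof}

In particular, $G$ acts trivially on $V$, $B/pB$ and $M_3$.

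\epoint{Definition}\label{generic} A class $c\in\HH^1(A)$, with reduction $\bar c\in\HH^1\otimes V$, is {\em generic} if both of the following maps are surjective:
\begin{align}
\HH^1(\Z/p^2)&\to\HH^2\otimes V,& b&\mapsto b\cup\bar c,\label{G1}\\
\HH^1(B)&\to\HH^2\otimes M_3,& z&\mapsto[z\cup\bar c].\label{G2}
\end{align}
These two conditions modulo $p$ control the whole tower.

\tpoint{Proposition}\label{lift}{\em A generic class $c$ with $\delta_2c=0$ lifts to a framed cocycle in $\pi$.}

\begin{proof}
Fix a framed cocycle representing $c$. Its reduction is a homomorphism $\bar c:G\to V$ vanishing on the $G_v$. Put
$$N_2=[\pi]_2,\qquad N_{i+1}=N_i^+,\qquad C_{i+1}=[N_i,\pi].$$
Then $C_3=[\pi]_3$, $C_i\subseteq N_i$ and $\bigcap N_i=1$. By Lemma \ref{group}, $C_{i+1}=C_i^+$, and $G$ acts trivially on $N_i/N_{i+2}$ and on $C_i/C_{i+2}$. For $i\geq3$ consider
$$M_i=C_i/C_{i+1}\ \subseteq\ Z_i=N_{i-1}/C_{i+1}.$$
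We have $[N_{i-1},[\pi]_2]\subseteq[C_i,\pi]\subseteq C_{i+1}$. So $Z_i$ is abelian, and $\pi$ acts on it through $A$. Give $Z_i$ the action twisted by $c$. The submodule $M_i$ is an $\F_p$-vector space with trivial action. We claim:
\begin{equation}\label{claim}
\text{the map }\HH^2(M_i)\to\HH^2(Z_i)\text{ is zero for all }i\geq3.
\end{equation}

The claim implies the proposition, as follows. Since $\delta_2c=0$, there is a lift $s_3$ of $c$ to $\pi/C_3$. Suppose given a lift $s_i$ of $c$ to $\pi/C_i$. The obstruction to lifting $s_i\bmod N_{i-1}$ to $\pi/C_{i+1}$ lies in $\HH^2(Z_i)$. It is the image of the obstruction in $\HH^2(M_i)$ to lifting $s_i$ itself, so it vanishes. Thus there is a framed cocycle $s_{i+1}$ in $\pi/C_{i+1}$ with $s_{i+1}\equiv s_i\bmod N_{i-1}$. The $s_i\bmod N_{i-1}$ are compatible, and define a framed cocycle in $\varprojlim\pi/N_i=\pi$.

We prove \eqref{claim} by induction, starting with $i=3$. As $Z_3/M_3=B$ is torsion-free, the sequence
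$$0\to M_3\to Z_3/pZ_3\to B/pB\to0$$
is exact. The middle term is a quotient of $N_2/N_4$, so the twisted action on it is $g*y=y+[\bar c(g),y]$. The connecting map $\HH^1(B)\to\HH^2(M_3)$ is therefore \eqref{G2}, up to sign. It is surjective, which gives \eqref{claim} for $i=3$.

Assume \eqref{claim} for $i$, and let $M'\subseteq M_{i+1}$ be the image of $[C_i,\pi]$. We treat $M'$ and $M_{i+1}/M'$ separately.

Let $\mathcal U=\Z/p^2\oplus V$, with action $g(n,x)=(n,x+n\bar c(g))$. The connecting map $\HH^1(\Z/p^2)\to\HH^2(V)$ is \eqref{G1} up to sign, so $\HH^2(V)\to\HH^2(\mathcal U)$ is zero. The submodule $C_i/C_{i+2}$ of $Z_{i+1}$ is killed by $p^2$, and the twisted action on it is $g*y=y+[\bar c(g),y]$. So each $y\in C_i/C_{i+2}$ defines an equivariant map
$$\mathcal U\to Z_{i+1},\qquad (n,x)\mapsto ny+[x,y].$$
It follows that $x\mapsto[x,y]$ induces the zero map $\HH^2(V)\to\HH^2(Z_{i+1})$. The elements $[x,y]$ span $M'$, and $\HH^2(M')=\HH^2\otimes M'$. Hence $\HH^2(M')\to\HH^2(Z_{i+1})$ is zero. Equivalently,
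\begin{equation}\label{inj}
\HH^2(Z_{i+1})\to\HH^2(Z_{i+1}/M')\quad\text{is injective.}
\end{equation}

Next, $N_{i-1}/[C_i,\pi]$ is abelian. So $y\mapsto y^p$ defines an equivariant homomorphism
$$Z_i\to N_i/[C_i,\pi]C_{i+2}=Z_{i+1}/M'.$$
It maps $M_i$ onto $M_{i+1}/M'$, because $C_{i+1}=C_i^p[C_i,\pi]$. Therefore $\HH^2(M_i)\to\HH^2(M_{i+1}/M')$ is surjective. By the inductive hypothesis, $\HH^2(M_{i+1}/M')\to\HH^2(Z_{i+1}/M')$ is zero. Together with \eqref{inj}, this proves \eqref{claim} for $i+1$.
\end{proof}

\tpoint{Theorem}\label{main}{\em Put $\Delta=(m+1)r^3$, and suppose that the cup rank is at least $R$, where $R\geq6\Delta$.
\begin{enumerate}
\item The non-generic classes occupy a proportion at most $2p^{3\Delta-R}$ of the cosets of $p\HH^1(A)$ in $\HH^1(A)$.
\item The set $\mathcal L$ of generic classes with $\delta_2c=0$ is non-empty, and each of its elements lifts to a framed cocycle in $\pi$.
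\item There is a $\Z_p$-linear map $\HH^1(A)\to\Z_p^e$, with $e\geq rd-\Delta$, under which the image of $\mathcal L$ has non-empty interior.
\end{enumerate}}

\begin{proof}
Let $\Omega=\HH^1(A)/p\subseteq\HH^1\otimes V$ and $\rho=R-2\Delta\geq4\Delta$. We use three pairings: those in \eqref{G1} and \eqref{G2}, and $[z\cup c]$ on $\Omega\times\Omega$. Each is the restriction of a pairing
$$(\HH^1\otimes P)\times(\HH^1\otimes V)\to\HH^2\otimes P',$$
induced by the cup product and a surjection $\mu:P\otimes V\to P'$. The target has dimension at most $\Delta$.

Let $\phi$ be a non-zero linear form on the target. There are $y\in P$ and $x\in V$ such that $\phi(-\otimes\mu(y\otimes x))$ is a non-zero form on $\HH^2$. So the pairing followed by $\ph$\hspace{0pt}$\phi$ has rank at least $R$. By \ref{rel}, each variable is restricted to a subspace of codimension at most $\Delta$, so the restricted pairing has rank at least $\rho$.

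Let $\beta$ denote one of the restricted pairings, and let $\ell$ be any linear map from the space of the first variable to the target. For a given $\phi\neq0$, the condition $\phi\circ(\ell+\beta(-,\bar c))=0$ holds for a proportion at most $p^{-\rho}$ of the $\bar c\in\Omega$. Summing over $\phi$,
\begin{equation}\label{bad}
\#\{\bar c\in\Omega:\ell+\beta(-,\bar c)\text{ is not surjective}\}\leq p^{\Delta-\rho}\,\#\Omega.
\end{equation}
The same bound holds if the target is replaced by a subspace containing the values of $\beta$ and $\ell$, since linear forms extend. Taking $\ell=0$ for the first two pairings proves (1).

Write $\HH^1(A)$ as a direct sum of non-zero cyclic $\Z_p$-modules with generators $z_1,\dots,z_n$, so that $\Omega=\F_p^n$. By \eqref{codim}, $n\geq rd-mr$ and at most $r$ of the $z_i$ are torsion. By Lemma \ref{quad}, $\delta_2$ is continuous and
$$\delta_2\Big(\sum t_iz_i\Big)=\sum_it_i\,\delta_2z_i+\sum_i\binom{t_i}2[z_i\cup z_i]+\sum_{i<j}t_it_j[z_i\cup z_j].$$
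Choose a surjection $\Z_p^h\to\HH^2(B)$ which is bijective modulo $p$, so $h\leq mr^2$. Since $[z_i\cup z_i]$ is divisible by $2$, the displayed expression lifts to a polynomial map $f:\Z_p^n\to\Z_p^h$ of degree at most $2$ with coefficients in $\Z_p$. The polar form of its reduction $\bar f$ is the third pairing $\beta$. The derivative of $\bar f$ at $\bar c$ is $\ell+\beta(-,\bar c)$, with $\ell$ independent of $\bar c$.

For a non-zero linear form $\phi$ on $\F_p^h$, the polar form of $\phi\bar f$ has rank at least $\rho$. So the mean of $\exp(2\pi i\,\phi\bar f/p)$ over $\Omega$ has absolute value at most $p^{-\rho/2}$, by the usual squaring of a Gauss sum. Hence $\bar f$ vanishes on a proportion at least
$$p^{-h}-p^{-\rho/2}\geq p^{-\Delta}-p^{-2\Delta}$$
of $\Omega$. By \eqref{bad}, the points which are non-generic, or at which the derivative is not surjective, form a proportion at most $3p^{-3\Delta}$. This is smaller, since $\Delta\geq8$. So $\bar f$ has a generic zero $\bar c$ with surjective derivative.

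By Hensel's lemma, there are $n-h$ coordinates whose values can be chosen freely among the lifts of those of $\bar c$, and then completed to a zero of $f$ above $\bar c$. All these zeros give elements of $\mathcal L$. With Proposition \ref{lift}, this proves (2). For (3), project onto those free coordinates whose generator is not torsion. Their number is at least $n-h-r\geq rd-\Delta$.
\end{proof}

\section{Cup products over number fields}

The aim of this section is Theorem \ref{fields}, which produces number fields satisfying the hypothesis of Theorem \ref{main}. We obtain large cup rank from an elementary abelian extension, unramified outside $S$, in which $\HH^2$ does not grow.

\subsection{Notation}\label{not3}
Let $k$ be a number field containing $\mu_{p^2}$, and identify $\mu_p$ with $\F_p$. Let $S=S_p\sqcup S_0$ be a finite set of finite primes, where $S_p$ consists of all the primes above $p$. For a finite extension $F$ of $k$, we write $S(F)$, or just $S$, for the set of primes above $S$, and similarly for other sets of primes. Let $G_{F,S}$ be the Galois group of the maximal extension of $F$ unramified outside $S$. Put
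$$H_S(F)=H^1(G_{F,S},\F_p),\qquad H(F_v)=H^1(F_v,\F_p),$$
$$W_\Sigma(F)=\{u\in H_S(F):u_v=0\text{ for all }v\in\Sigma\}\qquad(\Sigma=S\text{ or }S_p).$$
We abbreviate $W_{S_p}$ to $W$. Let $\HH^i_F$ denote the cohomology of \ref{rel} for $G=G_{F,S}$ and the groups $G_v=G_{F_v}$, $v\in S_0(F)$.

\subsection{Duality}\label{PT}
We recall what we need from local and Poitou--Tate duality \cite[Ch.~VII, VIII]{NSW}. The space $H(F_v)$ has dimension $[F_v:\Q_p]+2$ if $v\mid p$, and $2$ otherwise. The Hilbert symbol $\langle\ ,\ \rangle_v$ on it is non-degenerate and alternating. We normalize it so that $\langle\psi,u\rangle_v=\ord_v(\psi)\,u(\Fr_v)$ when $v\nmid p$ and $u$ is unramified. Here $\ord_v\psi\in\F_p$ is the valuation of a Kummer representative.

The image of $H_S(F)$ in $\bigoplus_{v\in S}H(F_v)$ is its own orthogonal complement. In particular,
\begin{equation}\label{h1}
\dim H_S(F)=r_2(F)+|S(F)|+\dim W_S(F),
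\end{equation}
where $r_2(F)=[F:\Q]/2$. The map $H^2(G_{F,S},\F_p)\to\bigoplus_{v\in S}\F_p$ given by the local invariants has kernel dual to $W_S(F)$, and its image is the hyperplane of sum zero. Finally, $H^3(G_{F,S},\F_p)=0$.

We draw two consequences. First, the cokernel of $H_S(F)\to\bigoplus_{v\in S_0}H(F_v)$ is dual to $W(F)/W_S(F)$. So \eqref{cone} gives
\begin{equation}\label{h2}
\dim\HH^2_F=\dim W(F)+|S_p(F)|-1,\qquad \HH^3_F=0.
\end{equation}
Second, let $T$ be a finite set of primes disjoint from $S$, and let $\eta_v\in H(F_v)$ for $v\in S$. There is a class $\chi\in H_{S\cup T}(F)$ with $\chi_v=\eta_v$ for $v\in S$ and $\ord_q\chi=1$ for $q\in T$, provided that
\begin{equation}\label{exist}
\sum_{q\in T}u(\Fr_q)=-\sum_{v\in S}\langle\eta_v,u\rangle_v\qquad\text{for all }u\in H_S(F).
\end{equation}
This follows from self-orthogonality for $S\cup T$, since the unramified subspace of $H(F_q)$ is its own orthogonal complement.

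For $\chi\in H^1(F,\F_p)$, let $F(\chi)$ be the corresponding cyclic extension.

\tpoint{Lemma}\label{stable}{\em Let $\Sigma=S$ or $S_p$, and let $T$ be finite, non-empty and disjoint from $S$. Let $\chi\in H_{S\cup T}(F)$ be ramified at every $q\in T$, with $\chi_v\neq0$ for all $v\in\Sigma$. Suppose that
\begin{itemize}
\item[(a)] no non-zero element of $W_\Sigma(F)$ vanishes on all the $\Fr_q$ with $q\in T$;
\item[(b)] every $\psi\in H_{S\cup T}(F)$ with $\psi_v\in\F_p\chi_v$ for all $v\in\Sigma$ lies in $W_\Sigma(F)+\F_p\chi$.
\end{itemize}
Then $\res:W_\Sigma(F)\to W_\Sigma(F(\chi))$ is bijective.}

\begin{proof}
It is injective because $\chi\notin W_\Sigma(F)$. Put $F'=F(\chi)$, and let $\sigma$ generate $\Gal(F'/F)$. A non-zero $\sigma$-invariant $w\in W_\Sigma(F')$ defines an abelian extension of $F$ of degree $p^2$. This extension is not cyclic, for otherwise the primes of $T$ would be totally ramified in it. So $w=\res\psi$ with $\psi$ as in (b). Therefore $W_\Sigma(F')^\sigma=\res W_\Sigma(F)$.

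Suppose $\sigma$ acts non-trivially on $W_\Sigma(F')$. As $\sigma-1$ is nilpotent, there is a $w\in W_\Sigma(F')$ with $(\sigma-1)w=\res u$ for some non-zero $u\in W_\Sigma(F)$. The prime $\mathfrak q$ above $q\in T$ is fixed by $\sigma$ and has residue degree $1$. So $u(\Fr_q)=((\sigma-1)w)(\Fr_{\mathfrak q})=0$, contradicting (a).
\end{proof}

\tpoint{Lemma}\label{tower}{\em Every finite extension $F$ of $k$ has a cyclic extension $F'$ of degree $p$ in which no prime of $S$ splits, and with $\dim W_S(F')=\dim W_S(F)$.}

\begin{proof}
Let $\Lambda$ be the image of $H_S(F)$ in $\bigoplus_{v\in S}H(F_v)$. Order $S$, and choose $\eta_v\in H(F_v)$ successively outside
$$H(F_v)\cap\Big(\Lambda+\sum_{v'<v}\F_p\eta_{v'}\Big).$$
This is possible because the subspace is isotropic, hence proper. Then no non-trivial combination of the $\eta_v$ lies in $\Lambda$.

By Chebotarev's theorem, every linear form on $H_S(F)$ is evaluation at $\Fr_q$ for infinitely many $q$. Choose $q_1,\dots,q_t$ whose Frobenius elements restrict to a basis of the dual of $W_S(F)$. Then choose $q_0$ so that \eqref{exist} holds for $T=\{q_0,\dots,q_t\}$. Let $\chi$ be the resulting class.

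Condition (a) of Lemma \ref{stable} holds for $\Sigma=S$. If $\psi$ is as in (b), reciprocity shows that $\sum_j\ord_{q_j}(\psi)\Fr_{q_j}$ vanishes on $W_S(F)$. Up to scalars, the only relation among the $\Fr_{q_j}$ on $W_S(F)$ is $\sum_j\Fr_{q_j}=0$. After subtracting a multiple of $\chi$, we may therefore assume $\psi\in H_S(F)$. By the choice of the $\eta_v$, we then have $\psi\in W_S(F)$. So (b) holds, and we take $F'=F(\chi)$.
\end{proof}

\tpoint{Lemma}\label{abelian}{\em Fix an integer $R\geq 0$. Let $E$ be obtained from $k$ by sufficiently many applications of Lemma \ref{tower}. Then there are $\chi_0,\dots,\chi_R\in H^1(E,\F_p)$ with the following properties, where $L=E(\chi_0,\dots,\chi_R)$.
\begin{enumerate}
\item The sets $T_j$ of primes outside $S$ at which $\chi_j$ ramifies are non-empty and pairwise disjoint.
\item The primes of $S_0(E)$ split completely in $L$, and each prime of $S_p(E)$ has a single prime of $L$ above it.
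\item $\res:W(E)\to W(L)$ is bijective.
\end{enumerate}}

\begin{proof}
We write $O(1)$ for a quantity bounded in terms of $p$, $k$, $S$ and $R$, independently of $E$. The local degrees $n_v=[E_v:\Q_p]$ for $v\mid p$, and hence $r_2(E)$, can be made as large as we wish. On the other hand,
$$t=\dim W(E)\leq\dim W_S(k)+2|S_0(k)|=O(1).$$

Suppose that $\chi_0,\dots,\chi_{i-1}$ have been constructed, with $0\le i\leq R$, so that (1)--(3) hold for the field $F$ they generate and $|T_j|=t+1$. The group $P=\Gal(F/E)$ is elementary abelian; let $\sigma_1,\dots,\sigma_i$ be a basis. By (1), $\res:H_S(E)\to H_S(F)$ is injective. Inflation--restriction for the set $S\cup T_0\cup\dots\cup T_{i-1}$, together with \eqref{h1}, gives
\begin{equation}\label{inv}
r_2(E)\leq\dim H_S(E)\leq\dim H_S(F)^P\leq r_2(E)+O(1).
\end{equation}
We construct $\chi_i$ in four steps.

\smallskip
{\em Step 1: the components at $p$.} Let $\Psi$ consist of the $\psi\in H_S(F)$ with $\psi_v\in\res H(E_v)$ for all $v\mid p$. Each $\sigma_l-1$ maps $\Psi$ into $W(F)$, so $\Psi^P$ has codimension at most $it$ in $\Psi$. By \eqref{inv}, $\res H_S(E)$ has codimension $O(1)$ in $\Psi$.

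Let $\Lambda$ be the image of $H_S(E)$ in $\bigoplus_{v\mid p}H(E_v)$. Let $\Lambda'$ consist of those elements of this direct sum whose restriction to $F$ is the localization of a class in $H_S(F)$. The local restriction maps have kernels of dimension $i$, so $\dim\Lambda'/\Lambda=O(1)$.

For $v\mid p$, the classes in $H_S(E)$ which vanish on $S-\{v\}$ have isotropic image in $H(E_v)$. Hence $\dim(\Lambda\cap H(E_v))\leq n_v/2+O(1)$. Since $\dim H(E_v)=n_v+2$ is large, we can choose $\eta_v\in H(E_v)$ successively outside $\Lambda'+\sum_{v'<v}\F_p\eta_{v'}$. Then $\res\eta_v\neq0$ in $H(F_v)$, and
\begin{equation}\label{trans}
\psi\in H_S(F),\quad\psi_v\in\F_p\res\eta_v\text{ for all }v\mid p\quad\Longrightarrow\quad\psi\in W(F).
\end{equation}
Put $\eta_v=0$ for $v\in S_0$.

\smallskip
{\em Step 2: a free submodule.} Let $\Xi=\Hom(H_S(F),\F_p)$. Choose $\omega_1,\dots,\omega_t\in\Xi$ restricting to a basis of the dual of $W(F)$. Choose $\omega_0\in\Xi$ with
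$$\omega_0(\res u)=-\sum_{v\in S}\langle\eta_v,u\rangle_v\qquad\text{for all }u\in H_S(E).$$
Let $Y\subseteq H_S(F)$ consist of the classes which vanish locally at $S_0(F)$, are orthogonal to $\res\eta_v$ at each $v\mid p$, and are killed by all the $P$-translates of $\omega_0,\dots,\omega_t$. It is a $P$-submodule of codimension $O(1)$, and $Y\cap W(F)=0$.

The injective hull of $H_S(F)$ is $\F_p[P]^n$, where $n=\dim H_S(F)^P$. By \eqref{h1}, $\dim H_S(F)\geq|P|\,r_2(E)$. So \eqref{inv} shows that $Y$ has codimension $O(1)$ in $\F_p[P]^n$. With $\nu=\sum_{\sigma\in P}\sigma$, it follows that $\dim\nu Y\geq r_2(E)-O(1)$. Elements whose images under $\nu$ are linearly independent generate a free $\F_p[P]$-module, because $\nu$ spans the socle of $\F_p[P]$. Thus $Y$ contains a free submodule $Y'$ of rank $t+i$.

Choose $e_1,\dots,e_{t+i}\in\Xi$ which vanish on $W(F)$ and restrict to an $\F_p[P]$-basis of the dual of $Y'$.

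\smallskip
{\em Step 3: the auxiliary primes.} Put
$$\xi_j=\omega_j+e_j\quad(1\leq j\leq t),\qquad \xi_0=\omega_0+\sum_{l=1}^i(\sigma_l-1)e_{t+l}-\sum_{j=1}^t\xi_j.$$
The group $\Xi$ is the Galois group over $F$ of a finite Galois extension of $E$. By Chebotarev's theorem, there are distinct primes $q_0,\dots,q_t$ of $E$, outside $S$ and the earlier $T_j$, which split completely in $F$ and lie under primes $\mathfrak q_j$ with $\Fr_{\mathfrak q_j}=\xi_j$. Let $T_i=\{q_0,\dots,q_t\}$.

On $P$-invariant classes, $\sum_j\xi_j$ agrees with $\omega_0$. So \eqref{exist} holds over $E$. We obtain $\chi_i\in H_{S\cup T_i}(E)$ with local components $\eta_v$ on $S$ and with $\ord_{q_j}\chi_i=1$.

\smallskip
{\em Step 4: verification.} Properties (1) and (2) hold for $F(\chi_i)$ by construction. For (3), apply Lemma \ref{stable} over $F$ with $\Sigma=S_p$. Condition (a) holds because $\xi_1,\dots,\xi_t$ restrict to a basis of the dual of $W(F)$.

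Let $\psi$ be as in (b), and put $f_j=\sum_{\sigma\in P}\ord_{\sigma\mathfrak q_j}(\psi)\,\sigma\in\F_p[P]$. For $u\in Y'$, all the symbols $\langle\psi,u\rangle_v$ with $v\in S(F)$ vanish. By reciprocity, $\sum_jf_j\xi_j$ vanishes on $Y'$. That is,
$$\sum_{j=1}^t(f_j-f_0)e_j+\sum_{l=1}^if_0(\sigma_l-1)e_{t+l}=0\quad\text{on }Y'.$$
By freeness, all the $f_j$ are equal, and $f_0$ is a multiple of $\nu$. So $\psi$ differs by a multiple of $\res\chi_i$ from a class in $H_S(F)$. That class lies in $W(F)$ by \eqref{trans}. This proves (b) and completes the induction.
\end{proof}

\tpoint{Theorem}\label{fields}{\em There is a constant $m_0$, depending only on $p$, $k$ and $S$, with the following property. For every $R$ there is a finite extension $K$ of $k$ such that
$$\dim\HH^2_K\leq m_0,\qquad|S(K)|\leq m_0,\qquad\dim\HH^1_K\geq R,$$
and the cup rank of $\HH^*_K$ is at least $R$.}

\begin{proof}
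Take $E$ and $L$ as in Lemma \ref{abelian}, and let $K=E(\chi_0+\dots+\chi_R)$. Then $\Gal(L/E)=\F_p^{R+1}$, and the inertia group at a prime of $T_j$ is the $j$th coordinate line. The subgroup $Q=\Gal(L/K)\cong\F_p^R$ contains none of these lines. So $L/K$ is unramified outside $S$. It is also split at $S_0$.

No prime above $p$ splits in $L/E$, so the maps $W(E)\to W(K)\to W(L)$ are injective. Their composite is bijective. By \eqref{h2}, the spaces $\HH^2_E$, $\HH^2_K$ and $\HH^2_L$ have the same dimension. This dimension and $|S(K)|$ are both at most $m_0=\dim W_S(k)+2p|S(k)|$.

Let $a:Q\to\F_p$ be a non-zero homomorphism, and let $M_a=\F_p[\varepsilon]/\varepsilon^2$, with $g$ acting by $1+a(g)\varepsilon$. Since $\HH^3_K=0$, the surjections $\F_p[Q]\to M_a\to\F_p$ induce surjections
$$\HH^2_L\cong\HH^2_K(\F_p[Q])\to\HH^2_K(M_a)\to\HH^2_K,$$
where the isomorphism is Shapiro's lemma. By equality of dimensions, they are bijective. Hence the connecting map $\HH^1_K\to\HH^2_K$ of $0\to\F_p\to M_a\to\F_p\to0$ is surjective. Up to sign, this map is the cup product with $a$.

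The elements of $\Hom(Q,\F_p)$ vanish on the $G_v$, so they give an $R$-dimensional subspace of $\HH^1_K$. We have shown that, for every $\lambda\neq0$, this subspace meets the radical of the pairing $\lambda(b\cup a)$ trivially. The theorem follows.
\end{proof}

\section{Applications}

We now combine Theorems \ref{main} and \ref{fields}, first for arbitrary hyperbolic curves and then for $\tripod$.

\subsection{Notation}\label{not4}
Let $X$ be a hyperbolic curve over $k$, and let $\pi$ be as in \eqref{hes}. It is a free pro-$p$ group or a pro-$p$ surface group. So $A$ is free of rank $r\geq2$, and $B$ is $\bigwedge^2A$ or its quotient by a primitive element, as required in \ref{not2}. The module $A$ is the $p$-adic Tate module of the semi-abelian variety $\Jac X$.

After a finite extension of $k$, we may assume that $\mu_{p^2}\subset k$, that the cusps are rational, and that $X$ has a rational base point. The base point gives an action of $G_k$ on $\pi$. After a further extension, this action is trivial on $\pi/\pi^{++}$. These conditions persist in all extensions of $k$.

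The image of a pro-$p$ section in $H^1(G_k,A)$ will be called its {\em class}. The class of a rational point is the Kummer class of its image in $\Jac X$. For a cusp $x$, let $I_x\subseteq A$ be the image of inertia, which is $\Z_p(1)$ or $0$. The classes of two sections at $x$ differ by an element coming from $H^1(G_k,I_x)$.

\subsection{Pro-$p$ sections of hyperbolic curves}
The next two corollaries together prove Theorem \ref{introA}.

\tpoint{Corollary}\label{global}{\em Let $k$ be a number field. There is a finite extension $K$ of $k$, and a family of continuum many pro-$p$ sections of $X_K$, none of which becomes geometric over any finite extension $K'$ of $K$. Their restrictions to any such $K'$ have continuum many distinct classes.}

\begin{proof}
Let $S$ contain the primes above $p$ and the primes of bad reduction of the pointed curve. The action on $\pi$ factors through $G_{k,S}$ \cite[XIII]{SGA1}. Apply Theorem \ref{fields} with $R=6(m_0+1)r^3$, and then Theorem \ref{main} with $G=G_{K,S}$.

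For $v\in S_0$, the torsion subgroup of $(\Jac X)(K_v)$ is finite, so $A^{G_v}=0$. By \eqref{cone}, the maps
$$\HH^1(A)\to H^1(G_{K,S},A)\to H^1(G_K,A)$$
are injective. So the elements of $\mathcal L$ are distinct classes of pro-$p$ sections of $X_K$. Their image in $\Z_p^e$ has positive Haar measure. We show that the classes which become geometric over a finite extension have image of measure zero. We use that the kernel of restriction to a finite extension is torsion.

The torsion subgroup of $\HH^1(A)$ is finite and $X(\bar k)$ is countable. So only countably many elements of $\HH^1(A)$ become the class of a rational point.

Suppose that two elements both become classes of sections at the cusp $x$. Then their difference has torsion image in $H^1(G_{K,S},A/I_x)$. All such elements therefore lie in one coset of a submodule of $\HH^1(A)$ whose rank is at most
$$\operatorname{rank}H^1(G_{K,S},I_x)\leq\dim H_S(K)\leq d+2m_0.$$
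Since $d\geq R>\Delta+2m_0$, we have $e\geq2d-\Delta>d+2m_0$. So this coset has image of measure zero in $\Z_p^e$.

There are finitely many cusps, so continuum many elements of $\mathcal L$ remain. Choose a section lifting each of them. The last assertion holds because restriction to $K'$ has finite kernel on $\HH^1(A)$.
\end{proof}

The sections constructed here are unramified outside $S$, and at each prime of $S_0$ they agree with the section of the base point. The set $S_0$ can be taken to contain any given finite set of primes not above $p$.

\tpoint{Corollary}\label{local}{\em Let $k$ be a finite extension of $\Q_p$ as in \ref{not4}. Over every finite extension $K$ of $k$ with $[K:\Q_p]\geq12r^3$, the curve $X$ has continuum many non-geometric pro-$p$ sections.}

\begin{proof}
Take $G=G_K$ and $S_0=\emptyset$, and put $N=[K:\Q_p]$. By local duality, $m=1$, $d=N+2$, and the cup product is non-degenerate. So Theorem \ref{main} applies with $\Delta=2r^3$, and gives $e\geq2(N+2)-2r^3>N+2$.

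The classes of the sections at a cusp lie in a coset of a submodule of rank at most $N+2$. The Kummer map is a continuous homomorphism of $p$-adic Lie groups, so the map $X(K)\to\Z_p^e$ is locally $\Q_p$-analytic, and its source has dimension $N$. Hence the geometric classes have image of measure zero in $\Z_p^e$, while $\mathcal L$ has image of positive measure.
\end{proof}

\epoint{Remark}\label{covers} Let $Y\to X$ be a geometrically connected finite \'etale cover which is Galois over $\bar k$. Let $\Pi$ be the quotient of $\pi_1^{\rm et}(X)$ by the kernel of the map from $\pi_1^{\rm et}(Y_{\bar k})$ to its maximal pro-$p$ quotient. Then $\pi_1^{(p)}(Y)$ is an open subgroup of $\Pi$, and it meets each decomposition group of $X$ in a decomposition group of $Y$. Theorem \ref{introA} for $Y$ therefore shows that the section conjecture for $\Pi$ also fails over all sufficiently large finite extensions of $k$.

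\subsection{Pro-$p$ sections of $\tripod$}
Use the tangential base point at $0$, as in \cite[\S3]{W3}. Then $\pi$ is free on generators $x$ and $y$, and the Galois action is unramified outside $p$. It has the form
$$g(x)=x^{\kappa(g)},\qquad g(y)=\mathfrak f(g)^{-1}y^{\kappa(g)}\mathfrak f(g),$$
where $\kappa$ is the cyclotomic character and $\mathfrak f(g)\in[\pi]_2$. The Abel--Jacobi map is $z\mapsto(z,1-z)$.

\tpoint{Corollary}\label{tripod}{\em Theorem \ref{introB} holds.}

\begin{proof}
Enlarge the given number field $k$ so that it contains $\mu_{p^2}$ and $G_k$ acts trivially on $\pi/\pi^{++}$. Take $S=S_p$, so that $\HH^*$ is the ordinary cohomology of $G_{K,S}$. Choose $K$ by Theorem \ref{fields}, with $R$ so large that $R\geq6\Delta$ and $2p^{3\Delta-R}\leq\epsilon$. This is possible because $\Delta\leq8(m_0+1)$.

We have $A=\Z_p(1)^2$ and $B=\Z_p(2)$. Kummer theory gives $\HH^1(A)=(U\otimes\Z_p)^2$. The subgroups generated by $x$ and by $y$ in $\pi/[\pi]_3$ are Galois-stable, so $\delta_2$ vanishes on each of the two factors. By Lemma \ref{quad}, $\delta_2(a,b)=\pm a\cup b$, which is Ellenberg's formula. The first assertion of Theorem \ref{introB} now follows from parts (1) and (2) of Theorem \ref{main}.

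The group $\HH^2(\Z_p(2))\cong K_2(\mathcal O_K[1/p])\otimes\Z_p$ is finite \cite[VI.8]{We}. So the non-empty set $\mathcal L$ is stable under translation by $p^j\HH^1(A)$ for some $j\geq1$. Since $U\times U$ surjects onto $\HH^1(A)/p^j$, the pairs with class in $\mathcal L$ contain a coset of $(U\times U)^{p^j}$.
\end{proof}

\epoint{Remark} A pair $(a,b)$ in this coset has compatible lifts on which every $\delta_n$ vanishes. It therefore satisfies all the conditions on pro-$p$ sections found in \cite{W1,W2,W3}. For example, by \cite[Theorem 1.2]{W3}, the order $n$ Massey product
$$\langle b^{-1},a^{-1},\dots,a^{-1},b^{-1}\rangle\subseteq H^2(G_K,\Z_p(n))$$
is defined and contains $0$ for $3\leq n<p$, exactly as it does when $b=1-a$.

\begin{thebibliography}{SGA1}

\bibitem[B]{B} B. J. Birch, {\em Forms in many variables}, Proc. Roy. Soc. London Ser. A 265 (1962), 245--263.

\bibitem[E]{E} J. Ellenberg, {\em 2-nilpotent quotients of fundamental groups of curves}, preprint, 2000.

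\bibitem[HMR]{HMR} F. Hajir, C. Maire and R. Ramakrishna, {\em On Ozaki's theorem realizing prescribed $p$-groups as $p$-class tower groups}, Algebra Number Theory 18 (2024).

\bibitem[H]{H} Y. Hoshi, {\em Existence of nongeometric pro-$p$ Galois sections of hyperbolic curves}, Publ. Res. Inst. Math. Sci. 46 (2010), 829--848.

\bibitem[L]{L} J. Labute, {\em Classification of Demushkin groups}, Canad. J. Math. 19 (1967), 106--132.

\bibitem[LW]{LW} M. Luo and T. Watanabe, {\em The section conjecture for generic pointed curves}, arXiv:2610.24986.

\bibitem[M]{M} S. Mochizuki, {\em The local pro-$p$ anabelian geometry of curves}, Invent. Math. 138 (1999), 319--423.

\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt and K. Wingberg, {\em Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem[O]{O} M. Ozaki, {\em Construction of maximal unramified $p$-extensions with prescribed Galois groups}, Invent. Math. 183 (2011), 649--680.

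\bibitem[P]{P} F. Pop, {\em On the birational $p$-adic section conjecture}, Compos. Math. 146 (2010), 621--637.

\bibitem[SGA1]{SGA1} A. Grothendieck, {\em Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[St]{St} J. Stix, {\em Rational points and arithmetic of fundamental groups}, Lecture Notes in Math. 2054, Springer, 2013.

\bibitem[We]{We} C. Weibel, {\em The $K$-book}, Grad. Stud. Math. 145, Amer. Math. Soc., 2013.

\bibitem[W1]{W1} K. Wickelgren, {\em On 3-nilpotent obstructions to $\pi_1$ sections for $\mathbb P^1_{\Q}-\{0,1,\infty\}$}, in The arithmetic of fundamental groups (PIA 2010), Springer, 2012.

\bibitem[W2]{W2} K. Wickelgren, {\em $n$-nilpotent obstructions to $\pi_1$ sections of $\tripod$ and Massey products}, Adv. Stud. Pure Math. 63 (2012); arXiv:1107.1790.

\bibitem[W3]{W3} K. Wickelgren, {\em Massey products $\langle y,x,x,\ldots,x,x,y\rangle$ in Galois cohomology via rational points}, arXiv:1601.06318.

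\bibitem[Z]{Z} Yu. G. Zarhin, {\em Noncommutative cohomology and Mumford groups}, Mat. Zametki 15 (1974), 415--419.

\end{thebibliography}

\end{document}
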